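\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hilb}[2]{\mathbf{Hilb}^{#1}_{#2}}
\newcommand{\Quot}[2]{\mathbf{Quot}^{#1}_{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
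\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Lefschetz theorem for Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $\Hilb{n}{p(t)}$ be the Hilbert scheme of the subschemes of $\PP^n$ with Hilbert polynomial $p(t)$, over an algebraically closed field $\K$, and let $d=\deg p(t)$. These schemes can have many components and arbitrary singularities \cite{Vakil}, and little is known about the topology of all of them at once. Hartshorne (1966) \cite{Hartshorne} proved that they are connected. Horrocks (1969) \cite{Horrocks} related the algebraic fundamental group of a projective scheme to that of the fixed locus of an additive group, and applied this to the simple connectedness of Hilbert schemes. The later proofs of connectedness by Pardue \cite{Pardue}, Peeva and Stillman \cite{PS} and Lella \cite[Chapter 3]{Lella} join the Borel-fixed points by chains of rational curves. They move one subscheme at a time, so they do not reach the higher homotopy and homology groups.

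More is known when $n$ is large compared with the coefficients of $p(t)$. Lella \cite[Section 2.6]{Lella} showed that the number of Borel-fixed points is independent of $n$ beyond a threshold that grows with these coefficients. Hoyois, Jelisiejew, Nardin, Totaro and Yakerson \cite{HJNTY} proved that the cohomology of the Hilbert scheme of $r$ points of $\Af^n$ is stable in degrees at most $2n-2r+2$. The limit $n\to\infty$ of Quot schemes of points is studied in \cite{Pielasa,AGMMR}, and stability results for the Chow groups of Chow varieties are given in \cite{CH}. We know of no stability theorem in higher degrees for arbitrary Hilbert polynomials with $d>0$.

\bigskip

We prove such a theorem, in a range that depends only on the codimension. For $d<m\leqslant n$, a linear subspace $\PP^m\subset\PP^n$ gives a closed subscheme $\Hilb{m}{p(t)}\subset\Hilb{n}{p(t)}$. Our main result (Theorem \ref{th:main}) is that \emph{its complement has a filtration by closed subsets whose successive differences are products $B\times\Af^{m-d}$}. This holds for every $p(t)$ and in every characteristic. Over $\CC$ it follows (Theorem \ref{th:lefschetz}) that the maps
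\[
\pi_i\big(\Hilb{m}{p(t)}\big)\longrightarrow\pi_i\big(\Hilb{n}{p(t)}\big),\qquad
H_i\big(\Hilb{m}{p(t)},\ZZ\big)\longrightarrow H_i\big(\Hilb{n}{p(t)},\ZZ\big)
\]
\emph{are bijective for $i\leqslant 2(m-d)-2$ and surjective for $i=2(m-d)-1$}. There are similar statements for \'etale cohomology, Chow groups, classes in the Grothendieck ring and numbers of points over finite fields. For each $d$ and $m$ the number $m-d$ is the best possible. The first case, $m=d+1$, already contains Hartshorne's theorem.

The statement has the form of the Lefschetz hyperplane theorem, but the classical proofs do not apply. For fixed $d$, $m$ and $n$ there is no bound on the codimension of $\Hilb{m}{p(t)}$, and no control of the singularities of its complement. A general projection does not help either, since whole components may parametrize subschemes that cannot be embedded in $\PP^m$.

The proof works without change for Quot schemes of split bundles, and for $\PP^n\times Y$ in place of $\PP^n$, where $Y$ is any projective scheme. We give it in this generality. It therefore covers multigraded Hilbert schemes of products of projective spaces, which by Cid-Ruiz \cite{CidRuiz} need not be connected.

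\bigskip

It is enough to treat a hyperplane $H$. In Section \ref{sec:cyl} we recall how the group $U$ of translations of $\PP^n\setminus H$ splits off affine spaces of the dimension of its orbits. The use of this group goes back to Horrocks. It cannot be enough, because many non-reduced subschemes supported on $H$ are fixed by $U$. In Section \ref{sec:layer} we describe a second source of affine spaces: the deformations of such a subscheme that change only the way in which its last layer along $H$ is attached.

The new idea is in Section \ref{sec:transl}, where we show that the two sources compensate each other. Every direction of $U$ that fails to move the lower layers allows us to differentiate the equations of the subscheme. Suitable differential operators produce deformations of the last layer, and Krull's height theorem counts them. In Section \ref{sec:main} we prove the main theorem and its consequences.

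\section{Filtrations by cylinders}\label{sec:cyl}

In this section we fix the notation and explain how products with an affine space will be produced.

Let $\PP^n=\operatorname{Proj}\K[x_0,\ldots,x_n]$ and let $Y$ be a projective $\K$-scheme with a very ample line bundle $\OO_Y(1)$. For a coherent sheaf $F$ on $\PP^n\times Y$, we write $F(t)$ for its twist by the pullback of $\OO_{\PP^n}(t)$. Its Hilbert polynomial is $\chi\big(F(t)\otimes\OO_Y(u)\big)\in\mathbb{Q}[t,u]$. We fix integers $a_1,\ldots,a_\rho$ and a polynomial $p=p(t,u)\neq0$, and we set
\[
E=\bigoplus_{i=1}^{\rho}\OO_{\PP^n\times Y}(-a_i),\qquad d=\deg_t p .
\]
We denote by $\Quot{n}{p}$ the projective scheme of the quotients $F=E/N$ with Hilbert polynomial $p$. For $Y=\Spec\K$ and $E=\OO$ it is $\Hilb{n}{p(t)}$, and $N$ is an ideal sheaf. The reader may keep to this case.

For $u\gg0$, the pushforward of $F\otimes\OO_Y(u)$ to $\PP^n$ has Hilbert polynomial $p(t,u)$, and its support is the image of $\Supp F$. Hence
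\begin{equation}\label{eq:fibres}
\text{every fiber of }\Supp F\to Y\text{ has dimension at most }d.
\end{equation}

Let $H=\{x_n=0\}\times Y$ and $\overline{E}=E/x_nE$. The quotients killed by $x_n$ form the closed subscheme $\Quot{n-1}{p}\subset\Quot{n}{p}$. The group $U=\mathbb{G}_a^n$ acts on $\PP^n\times Y$, on $E$ and on $\Quot{n}{p}$ by
\[
x_i\longmapsto x_i+v_ix_n\quad(0\leqslant i<n),\qquad x_n\longmapsto x_n .
\]

\begin{definition}
A scheme $T$ of finite type over $\K$ is \emph{$e$-cylindrical} if there are closed subsets $\emptyset=Z_0\subset Z_1\subset\cdots\subset Z_l=T$ such that each $Z_i\setminus Z_{i-1}$, with its reduced structure, is isomorphic to $B_i\times\Af^e$ for some variety $B_i$.
\end{definition}

An $(e+1)$-cylindrical scheme is $e$-cylindrical. If a closed subset of $T$ and its complement are both $e$-cylindrical, so is $T$. We will use the following form of Rosenlicht's theorem on generic quotients. It is the unipotent case of a statement proved by Popov for connected solvable groups.

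\begin{theorem}[{\cite[\S7]{Popov}}]\label{th:popov}
Let a connected unipotent group act on an irreducible variety over $\K$. Then some stable dense open subset is isomorphic to $B\times\Af^r$, in such a way that the orbits are the fibers of the projection to $B$.
\end{theorem}

A \emph{linear scheme} over $R$ is a scheme $\Spec\Sym\mathcal{Q}$, with $\mathcal{Q}$ coherent on $R$.

\begin{definition}
A scheme $T$ is \emph{affine-linear} over $R$ if it is the preimage of a section under a homomorphism of linear schemes over $R$. The kernel $W$ of this homomorphism is the \emph{direction} of $T$.
\end{definition}

The direction is again a linear scheme. Each fiber $T_z$ is either empty or an affine space over the residue field of $z$. Over any $R$-scheme, a section of $T$ identifies $T$ with $W$.

\begin{lemma}\label{lem:generic}
Let $T$ be affine-linear over a scheme $R$ of finite type over $\K$. Suppose that $U$ acts on $T$ and on $R$, that $T\to R$ is equivariant, and that
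\[
\dim (U\cdot z)+\dim T_z\geqslant e
\]
for every closed point $z\in R$ with $T_z\neq\emptyset$. Then $T$ is $e$-cylindrical.
\end{lemma}

\begin{proof}
We may assume $R$ reduced and non-empty. By Noetherian induction on the closed $U$-stable subsets of $R$, it suffices to find a non-empty $U$-stable open subset over which $T$ is empty or is a product with $\Af^e$. So we may shrink $R$ to such open subsets. Since $U$ is connected, we may first assume $R$ integral.

If the generic fiber of $T$ is empty, then $T$ is empty over a dense open subset and over all its translates, and we are done. Otherwise the generic fiber has a rational point, so $T$ has a section over a dense open subset. Replacing $R$ by the union of the translates of this subset, we may assume that $T$ has sections locally on $R$. Then $\dim W_z=\dim T_z$ is constant on the orbits. We shrink $R$ to the open subset where this dimension takes its least value $w$. As $R$ is reduced, $W$ is now a vector bundle of rank $w$, and $T$ is a Zariski torsor under it.

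By Theorem \ref{th:popov} we may assume $R=B\times\Af^r$, where $r$ is the dimension of the orbits and $B$ is affine. By the Quillen--Suslin theorem $W$ is trivial over $\Af^r_{\K(B)}$, hence over $R$ after shrinking $B$. The torsor is trivial because $R$ is affine. Thus $T\simeq B\times\Af^{r+w}$, and $r+w\geqslant e$.
\end{proof}

\section{Deformations of the last layer}\label{sec:layer}

We now consider the quotients supported on $H$. For $k\geqslant0$ let $Q_k\subset\Quot{n}{p}$ be the closed subscheme of the quotients of $E/x_n^{k+1}E$. In particular $Q_0=\Quot{n-1}{p}$.

\begin{definition}\label{def:layer}
Let $k\geqslant1$ and let $F=E/N$ be a point of $Q_k\setminus Q_{k-1}$. Set
\[
N'=N+x_n^kE,\qquad F'=E/N',\qquad G=E/(N:x_n^k).
\]
We call $F'$ the \emph{truncation} of $F$ and $G$ its \emph{last layer}.
\end{definition}

Thus $G$ is a non-zero quotient of $\overline{E}$, and multiplication by $x_n^k$ gives an exact sequence
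\begin{equation}\label{eq:ext}
0\longrightarrow G(-k)\longrightarrow F\longrightarrow F'\longrightarrow0 .
\end{equation}
We write $\pi$ for the projections from $E$ and from $\overline E$ to $G$, and for their twists.

For a polynomial $p'\neq p$, let $T_{k,p'}\subset Q_k$ be the locally closed subscheme that represents the families $F$ for which $F/x_n^kF$ is flat with Hilbert polynomial $p'$. It is a stratum of a flattening stratification \cite[Theorem 5.13]{Nitsure}. Let $R_{k,p'}$ be the product of Quot schemes that parametrizes the pairs $(F',G)$, where $F'$ is a quotient of $E/x_n^kE$ with Hilbert polynomial $p'$, and $G$ is a quotient of $\overline E$ such that $G(-k)$ has Hilbert polynomial $p-p'$. The group $U$ acts on both schemes.

\begin{proposition}\label{prop:torsor}
The assignment $F\mapsto(F',G)$ is a $U$-equivariant morphism, and it makes $T_{k,p'}$ affine-linear over $R_{k,p'}$. If the fiber over a closed point $(E/N',G)$ is non-empty, then it is an affine space under
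\[
\Hom\big(N'/x_n^kE,\ G(-k)\big).
\]
\end{proposition}

\begin{proof}
We work over an arbitrary base. If $F=E/N$ and $F'=E/N'$ are flat, then so is $N'/N=x_n^kF$, and its formation commutes with base change. We obtain a point $(F',G)$ of $R_{k,p'}$. The projection from $N'$ to $N'/N$ is a homomorphism
\begin{equation}\label{eq:phi}
\varphi:N'\longrightarrow G(-k)\qquad\text{with}\qquad\varphi(x_n^kf)=\pi(f)
\end{equation}
for all local sections $f$ of $E(-k)$.

Conversely, take a point $(E/N',G)$ of $R_{k,p'}$ and a map $\varphi$ as in \eqref{eq:phi}, and put $N=\ker\varphi$. Since $\varphi$ is surjective on $x_n^kE$, we have $N+x_n^kE=N'$. Since $x_n$ kills $G$, we have $x_n^{k+1}E\subset N$. The sheaf $E/N$ fits in the sequence \eqref{eq:ext}, so it is flat with Hilbert polynomial $p$. The two constructions are inverse to each other.

As $G$ is flat, the functors $\Hom(N',G(-k))$ and $\Hom(E(-k),G(-k))$ are represented by linear schemes over $R_{k,p'}$ \cite[Theorem 5.8]{Nitsure}. Composition with $x_n^k:E(-k)\to N'$ is a homomorphism between them, and $T_{k,p'}$ is the preimage of the section $\pi$. The kernel consists of the maps that vanish on $x_n^kE$.
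\end{proof}

Descriptions of this kind are standard; an analogue for the restriction of a quotient to a subbundle is in \cite[Section 2]{Ramkumar}. The issue is whether these fibers are large.

\begin{example}
Consider the Borel-fixed ideal $(x_3^2,x_3x_2,x_2^2)$, which defines a point of $\Hilb{3}{3t+1}$ fixed by $U$. Here $k=1$, $N'=(x_3,x_2^2)$ and $G=\OO_\Lambda$, where $\Lambda$ is the line $x_3=x_2=0$. The space $\Hom(\OO_H(-2),\OO_\Lambda(-1))$ consists of the linear forms $\ell(x_0,x_1)$, and the fiber is the affine plane of the ideals
\[
(x_3^2,\ x_3x_2,\ x_2^2-\ell\,x_3).
\]
The line $\ell=cx_1$ is the affine part of one of the Borel rational curves of \cite[Section 3.1]{Lella}.
\end{example}

\section{The ideal of translations}\label{sec:transl}

Throughout this section $F=E/N$ is a closed point of $Q_k\setminus Q_{k-1}$, with $k\geqslant1$, and we use the notation of Definition \ref{def:layer}. For $0\leqslant j<k$ let $L_j\subset\overline E$ be the image of $(N':x_n^j)$. If $x_n^jf\in N+x_n^kE$ with $j<k$, then $x_n^kf\in N+x_n^{k+1}E=N$. Hence
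\begin{equation}\label{eq:layers}
\pi(L_j)=0\qquad\text{for }0\leqslant j<k .
\end{equation}
The sheaf $L_0$ is a quotient of $N'/x_n^kE$. Our aim is to construct many homomorphisms $L_0\to G(-k)$.

We will compute on the chart $x_0\neq0$, with coordinates $y_i=x_i/x_0$, and we trivialize all twists by powers of $x_0$. Let $\Spec C$ be the disjoint union of the members of a finite affine open covering of $Y$, and let $A=C[y_1,\ldots,y_{n-1}]$. A sheaf on $H$ gives an $A$-module, which we denote by the same letter. In particular $\overline E=A^\rho$ and $E=A^\rho[y_n]$. For $s\leqslant n-1$ and $\alpha\in\NN^s$, we define the divided derivatives $D^\alpha$ by
\[
f(y+v)=\sum_{\alpha\in\NN^s}(D^\alpha f)\,v^\alpha,\qquad y+v=(y_1+v_1,\ldots,y_s+v_s,y_{s+1},\ldots,y_{n-1}).
\]

\begin{lemma}\label{lem:coordinates}
After a linear change of $x_0,\ldots,x_{n-1}$, the form $x_0$ is a non-zerodivisor on $G$, and there is an integer $s\geqslant n-1-\dim(U\cdot N')$ such that
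\[
\pi(D^\alpha f)=0\qquad\text{for all }f\in L_0\text{ and all }\alpha\in\NN^s\text{ with }|\alpha|<k .
\]
\end{lemma}

\begin{proof}
Let $N^*$ be the flat limit of $N'$ under the substitution $x_n\mapsto\lambda x_n$, as $\lambda\to0$. It contains the terms of lowest order in $x_n$ of the local sections of $N'$. So it contains the subsheaf
\[
L_0\oplus x_nL_1\oplus\cdots\oplus x_n^{k-1}L_{k-1}\oplus x_n^kE .
\]
The quotient of $E$ by this subsheaf is $\bigoplus_j x_n^jF'/x_n^{j+1}F'$, which has the same Hilbert polynomial as $F'$. Hence the subsheaf is equal to $N^*$.

The substitution normalizes $U$ and acts on it by scalars. Therefore the stabilizers in $U$ of the members with $\lambda\neq0$ all have dimension $n-\dim(U\cdot N')$. By semicontinuity, the stabilizer of $N^*$ has at least this dimension. Its $\K$-points form a subgroup $V_0\subset\K^n$. This subgroup is stable under scalars, because $N^*$ is fixed by the substitution. So $V_0$ is a linear subspace, in any characteristic.

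Take for $x_0$ a general linear combination of $x_0,\ldots,x_{n-1}$, so that it vanishes at no associated point of $G$. Let $V=V_0\cap\{v_0=0\}$ and $s=\dim V$. Choose $x_1,\ldots,x_{n-1}$ so that $V$ is the coordinate subspace of $v_1,\ldots,v_s$.

Let $f\in L_0$. On the chart $x_0\neq0$ we have $f\in N^*$, so for every $v\in V$
\[
f(y+y_nv)=\sum_\alpha y_n^{|\alpha|}(D^\alpha f)\,v^\alpha\ \in\ N^* .
\]
As $\K$ is infinite, each $y_n^{|\alpha|}D^\alpha f$ belongs to $N^*$. For $|\alpha|<k$ this says that $D^\alpha f\in L_{|\alpha|}$, and we conclude by \eqref{eq:layers}.
\end{proof}

From now on we use these coordinates. We regard $v_1,\ldots,v_s$ as variables and set $\mm=(v_1,\ldots,v_s)\subset\K[v]$.

\begin{definition}
Consider the Taylor expansion along the last layer,
\[
\tau:L_0\longrightarrow G\otimes_\K\K[v],\qquad\tau(f)=\sum_\alpha\pi(D^\alpha f)\otimes v^\alpha .
\]
The \emph{ideal of translations} of $F$ is the ideal $\ma\subset\K[v]$ generated by the polynomials $(\mu\otimes1)\tau(f)$, for all $f\in L_0$ and all $\K$-linear forms $\mu:G\to\K$.
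\end{definition}

Equivalently, $\ma$ is the smallest ideal such that $\tau(L_0)\subset G\otimes\ma$. For a subscheme $X\subset\PP^n$, it defines the scheme of the translations that carry the last layer of $X$ into $X\cap H$.

\begin{lemma}\label{lem:krull}
We have $\ma\subset\mm^k$ and $\dim_\K\ma/\mm\ma\geqslant s-d$.
\end{lemma}

\begin{proof}
The inclusion is Lemma \ref{lem:coordinates}. Let $(b,\eta)\in\Af^{n-1}\times\Spec C$ be a closed point of $\Supp G$. There is one, because $G\neq0$ and $x_0$ is a non-zerodivisor on it. The values at $(b,\eta)$ of the elements of $\ker(\pi:A^\rho\to G)$ form a proper subspace of $\K^\rho$.

Let $v\in\K^s$ be a zero of $\ma$. For every $f\in L_0$ we have $\pi(f(y+v))=0$, so $f(b+v,\eta)$ lies in that proper subspace. Thus $(b+v,\eta)$ is in the support of $\overline E/L_0=F/x_nF$. By \eqref{eq:fibres}, the zero set of $\ma$ has dimension at most $d$. It contains the origin, because $k\geqslant1$. By Krull's height theorem the localization $\ma_\mm$ needs at least $s-d$ generators.
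\end{proof}

\begin{proposition}\label{prop:homs}
There is an injective $\K$-linear map from $(\ma/\mm\ma)^*$ to the space of homomorphisms of sheaves $L_0\to G(-k)$ on $H$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first work on the chart. For $g\in A$ and $f\in L_0$,
\[
\tau(gf)=g(y+v)\,\tau(f)\equiv g(y)\,\tau(f)\quad\text{modulo }G\otimes\mm\ma .
\]
So $\tau$ induces an $A$-linear map $L_0\to G\otimes\ma/\mm\ma$. Each $\theta\in(\ma/\mm\ma)^*$ then gives an $A$-linear map $\varphi_\theta=(1\otimes\theta)\circ\tau:L_0\to G$. If $\varphi_\theta=0$, then $\theta$ vanishes on all the generators $(\mu\otimes1)\tau(f)$ of $\ma$. These span $\ma/\mm\ma$, so $\theta=0$.

\textbf{Step 2.} We extend $\varphi_\theta$ across $x_0=0$. By the Artin--Rees lemma, $\ma\cap\mm^M\subset\mm\ma$ for some $M>k$. Hence $\theta$ is a linear form on $\ma/(\ma\cap\mm^M)$. By Lemma \ref{lem:krull} this is a subspace of $\mm^k/\mm^M$. Extend $\theta$ to the whole space and set $c_\alpha=\theta(v^\alpha)$. Then
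\[
\varphi_\theta(f)=\sum_{k\leqslant|\alpha|<M}c_\alpha\,\pi(D^\alpha f).
\]
The divided derivative of order $\alpha$ in the homogeneous variables $x_1,\ldots,x_s$ lowers degrees by $|\alpha|$. It defines a $\K$-linear map of sheaves $D^\alpha:\overline E\to\overline E(-|\alpha|)$ on the whole of $H$. Since it commutes with multiplication by $x_0$, on the chart it is the operator used so far. Only terms with $|\alpha|\geqslant k$ occur in $\varphi_\theta$, so
\[
\Phi_\theta=\sum_{k\leqslant|\alpha|<M}c_\alpha\,x_0^{|\alpha|-k}\,\pi\circ D^\alpha\ :\ L_0\longrightarrow G(-k)
\]
is a $\K$-linear map of sheaves on $H$ that extends $\varphi_\theta$.

A local section of $G(-k)$ that vanishes where $x_0\neq0$ is zero, because $x_0$ is a non-zerodivisor on $G$. Applying this to $\Phi_\theta(gf)-g\Phi_\theta(f)$, we see that $\Phi_\theta$ is $\OO_H$-linear. For the same reason $\Phi_\theta$ is determined by $\varphi_\theta$. So $\theta\mapsto\Phi_\theta$ is well defined, linear and injective.
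\end{proof}

\begin{theorem}\label{th:inequality}
For every closed point of $Q_k\setminus Q_{k-1}$, with $k\geqslant1$,
\[
\dim(U\cdot N')+\dim_\K\Hom\big(N'/x_n^kE,\ G(-k)\big)\ \geqslant\ n-d-1 .
\]
\end{theorem}

\begin{proof}
Since $L_0$ is a quotient of $N'/x_n^kE$, Proposition \ref{prop:homs} and Lemma \ref{lem:krull} show that the second term is at least $s-d$. By Lemma \ref{lem:coordinates} the first is at least $n-1-s$.
\end{proof}

\begin{example}
Neither term can be omitted. Let $1\leqslant d\leqslant n-2$, and let $\Lambda\subset\PP^n$ be the $d$-plane with ideal $I_\Lambda=(x_n,\ldots,x_{d+1})$.

For $N=(x_n^3,x_{n-1},\ldots,x_{d+1})$ we have $k=2$ and $G=\OO_\Lambda$. The sheaf $N'/x_n^2\OO$ is generated by linear forms, so it has no non-zero map to $\OO_\Lambda(-2)$. The orbit of $N'$ has dimension exactly $n-d-1$.

For $N=I_\Lambda^{k+1}$ we have again $G=\OO_\Lambda$, but now $N'$ is fixed by $U$. Here $s=n-1$ and $\ma=(v_{d+1},\ldots,v_{n-1})^{k+1}$. Proposition \ref{prop:homs} gives the flat family
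\[
x_nI_\Lambda^{k}+\big(x^\alpha-c_\alpha\,x_0x_n^k\big),\qquad c_\alpha\in\K,
\]
where $x^\alpha$ runs over the monomials of degree $k+1$ in $x_{d+1},\ldots,x_{n-1}$.
\end{example}

\section{The Lefschetz theorem}\label{sec:main}

We can now put the orbits and the deformations of the last layer together.

\begin{theorem}\label{th:main}
Let $d<m\leqslant n$. Then $\Quot{n}{p}\setminus\Quot{m}{p}$ is $(m-d)$-cylindrical. In particular, so is $\Hilb{n}{p(t)}\setminus\Hilb{m}{p(t)}$ for every Hilbert polynomial $p(t)$ of degree $d$.
\end{theorem}

\begin{proof}
By induction on $n$ we may assume $m=n-1$. Set $e=n-d-1$.

The union $Q_\infty$ of the closed sets $Q_0\subset Q_1\subset\cdots$ is the locus of the quotients supported on $H$. Its complement is the image of the part of the support of the universal quotient lying outside $H$, so $Q_\infty$ is constructible. Each of its finitely many generic points lies in some $Q_k$. Hence $Q_\infty=Q_k$ for $k\gg0$. It suffices to show that $\Quot{n}{p}\setminus Q_\infty$ and all the sets $Q_k\setminus Q_{k-1}$, $k\geqslant1$, are $e$-cylindrical.

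Let $F\notin Q_\infty$. The group $U$ acts by translations on the first factor of $(\PP^n\times Y)\setminus H=\Af^n\times Y$, and the stabilizer of $F$ preserves the non-empty set $\Supp F\setminus H$. By \eqref{eq:fibres} the stabilizer has dimension at most $d$, so $\dim(U\cdot F)\geqslant n-d$. Thus Lemma \ref{lem:generic} applies with $T=R=\Quot{n}{p}\setminus Q_\infty$.

The set $Q_k\setminus Q_{k-1}$ is the disjoint union of finitely many strata $T_{k,p'}$. The Hilbert polynomial of $F/x_n^kF$ with respect to $\OO(1)\boxtimes\OO_Y(1)$ is upper semicontinuous \cite[Theorem 5.13]{Nitsure}, and where it is constant the polynomial $p'$ is locally constant. So the strata can be ordered in such a way that their partial unions are closed. By Proposition \ref{prop:torsor}, each $T_{k,p'}$ is affine-linear over $R_{k,p'}$. The orbit of a pair $(F',G)$ maps onto the orbit of $F'$. Hence Theorem \ref{th:inequality} gives the hypothesis of Lemma \ref{lem:generic}, and $T_{k,p'}$ is $e$-cylindrical.
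\end{proof}

\subsection{Homotopy and homology}

Here $\K=\CC$ and all spaces have the classical topology. A pair $(X,Z)$ is \emph{$r$-connected} if every map $(D^i,S^{i-1})\to(X,Z)$ with $0\leqslant i\leqslant r$ is homotopic, relative to $S^{i-1}$, to a map into $Z$.

\begin{lemma}\label{lem:homotopy}
Let $X$ be a complex projective scheme and $Z$ a closed subscheme, with $(X\setminus Z)_{\mathrm{red}}\simeq B\times\Af^e$. Then $(X,Z)$ is $(2e-1)$-connected.
\end{lemma}

\begin{proof}
The pair can be triangulated, so $Z$ is a strong deformation retract of an open neighborhood $\Omega$. The set $X\setminus\Omega$ is compact. After rescaling, it lies in $B_0\times\{|v|\leqslant1\}$ with $B_0\subset B$ compact. Choose a continuous function $\beta:B\to[0,1]$ equal to $1$ on $B_0$ and with compact support $B_1$.

Let $f:(D^i,S^{i-1})\to(X,Z)$ with $i<2e$. On the open set $O=f^{-1}(X\setminus Z)$ write $f=(f_1,f_2)$. Since $i<2e$, smooth approximation and Sard's theorem give a map $g:O\to\CC^e\setminus\{0\}$ with $|g-f_2|<1$. Choose $\gamma:O\to[0,1]$ with compact support and equal to $1$ on the compact set $f^{-1}(B_1\times\{|v|\leqslant1\})$. We deform $f_2$ linearly to $f_2+\gamma(g-f_2)$. The new map avoids $B_1\times\{0\}$, hence also $B_1\times\{|v|<\varepsilon\}$ for some $\varepsilon>0$.

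Let $h_\sigma$, $\sigma\in[0,1]$, be a radial isotopy of $\CC^e$ supported in $\{|v|\leqslant3\}$, such that $h_0$ is the identity and $h_1(\{|v|<\varepsilon\})\supset\{|v|\leqslant1\}$. The isotopy $(b,v)\mapsto(b,h_{\sigma\beta(b)}(v))$ has compact support, so it extends to $X$ by the identity on $Z$. It moves our map into $\Omega$, and we then retract onto $Z$.
\end{proof}

\begin{theorem}\label{th:lefschetz}
Let $d<m\leqslant n$. The pair $\big(\Quot{n}{p},\Quot{m}{p}\big)$ is $\big(2(m-d)-1\big)$-connected. Hence, for every base point, the inclusion induces maps on $\pi_i$ and on $H_i(-,\ZZ)$ that are bijective for $i\leqslant2(m-d)-2$ and surjective for $i=2(m-d)-1$.
\end{theorem}

\begin{proof}
Add $\Quot{m}{p}$ to each term of the filtration given by Theorem \ref{th:main}. We get closed subsets
\begin{equation}\label{eq:chain}
\Quot{m}{p}=Z_0\subset Z_1\subset\cdots\subset Z_l=\Quot{n}{p},\qquad Z_j\setminus Z_{j-1}\simeq B_j\times\Af^{m-d}.
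\end{equation}
Lemma \ref{lem:homotopy} applies to each pair $(Z_j,Z_{j-1})$.
\end{proof}

\subsection{Algebraic invariants}

We return to an arbitrary algebraically closed field.

\begin{corollary}\label{cor:algebraic}
Let $d<m\leqslant n$ and $e=m-d$.
\begin{enumerate}
\item[(i)] For a prime $\ell\neq\operatorname{char}\K$, the restriction $H^i_{\textnormal{\'et}}(\Quot{n}{p},\ZZ/\ell^a)\to H^i_{\textnormal{\'et}}(\Quot{m}{p},\ZZ/\ell^a)$ is bijective for $i\leqslant2e-2$ and injective for $i=2e-1$.
\item[(ii)] The map of Chow groups $\CH_i(\Quot{m}{p})\to\CH_i(\Quot{n}{p})$ is bijective for $i\leqslant e-2$ and surjective for $i=e-1$.
\item[(iii)] In the Grothendieck ring of varieties, $[\Quot{n}{p}]\equiv[\Quot{m}{p}]$ modulo $[\Af^1]^e$.
\item[(iv)] If $Y$ and $\OO_Y(1)$ are defined over $\FF_q$, then $\#\Quot{n}{p}(\FF_q)\equiv\#\Quot{m}{p}(\FF_q)$ modulo $q^e$.
\end{enumerate}
\end{corollary}

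\begin{proof}
For (i) and (ii) we consider one step of \eqref{eq:chain}. We have $H^i_c(B\times\Af^e,\ZZ/\ell^a)=0$ for $i<2e$, and (i) follows from the exact sequence of cohomology with compact supports. For (ii) we use Bloch's localization sequence \cite{Bloch}
\[
\CH_i(B_j\times\Af^e,1)\longrightarrow\CH_i(Z_{j-1})\longrightarrow\CH_i(Z_j)\longrightarrow\CH_i(B_j\times\Af^e)\longrightarrow0 .
\]
By homotopy invariance $\CH_i(B_j\times\Af^e,r)=\CH_{i-e}(B_j,r)$, and this group vanishes for $i-e+r<0$. Statement (iii) is immediate from \eqref{eq:chain}.

For (iv) we may assume $m=n-1$. We count the points in the pieces $T\to R$ used in the proof of Theorem \ref{th:main}, which are defined over $\FF_q$. A geometric $U$-orbit of dimension $r$ in $R$ that contains an $\FF_q$-point is isomorphic to a quotient of $U$. So it is a connected unipotent group over $\FF_q$ and has $q^r$ rational points. The fibers of $T$ over these points are all empty, or all affine spaces of the same dimension $w$, with $r+w\geqslant e$. Hence each orbit contributes a multiple of $q^e$.
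\end{proof}

\subsection{The special case of small codimension}

The first values of $m-d$ give the following statement, which is meaningful also when the schemes are disconnected.

\begin{corollary}\label{cor:components}
The number of connected components of $\Quot{n}{p}$ is the same for all $n\geqslant d+1$. Over $\CC$, the groups $\pi_1$ and $\pi_2$ of each component are the same for all $n\geqslant d+2$. This applies in particular to the multigraded Hilbert schemes of $\PP^n\times Y$.
\end{corollary}

\begin{proof}
Use Corollary \ref{cor:algebraic}(i) with $e=1$ and Theorem \ref{th:lefschetz} with $m=d+2$.
\end{proof}

\begin{remark}
For $\Hilb{n}{p(t)}$ we recover Hartshorne's theorem. Every non-zero ideal sheaf of $\PP^{d+1}$ is uniquely a product of a principal ideal and an ideal of codimension at least two. So, if $\Hilb{d+1}{p(t)}$ is non-empty, multiplication is a homeomorphism
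\[
\PP^M\times\Hilb{d+1}{p_1(t)}\longrightarrow\Hilb{d+1}{p(t)}
\]
for some $M$ and some $p_1(t)$ that is zero or has degree less than $d$. Connectedness follows from Corollary \ref{cor:components} by induction on $d$. Over $\CC$, the surjectivity on $\pi_1$ in Theorem \ref{th:lefschetz} gives simple connectedness by the same induction.
\end{remark}

We conclude by showing that the range cannot be enlarged.

\begin{example}
Fix $0\leqslant d<m$ and let $p(t)=\binom{t+d+1}{d+1}-\binom{t+d-1}{d+1}$. The subschemes with this Hilbert polynomial are the quadric hypersurfaces of the $(d+1)$-planes, and $\Hilb{n}{p(t)}$ is a projective bundle over the Grassmannian of $(d+1)$-planes of $\PP^n$ (see \cite{SS}). The smallest Schubert cell of $(d+1)$-planes of $\PP^{m+1}$ not contained in $\PP^m$ has dimension $m-d$. Therefore
\[
b_{2(m-d)}\big(\Hilb{m+1}{p(t)}\big)=b_{2(m-d)}\big(\Hilb{m}{p(t)}\big)+1 .
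\]
So the pair is not $2(m-d)$-connected, and the complement is not $(m-d+1)$-cylindrical.
\end{example}

\begin{remark}
The passage from cylinders to homotopy uses properness. For this reason our results say nothing about open subsets of the Hilbert scheme. In particular they do not decide the connectedness of the locus of locally Cohen--Macaulay space curves discussed in \cite[Chapter 6]{Lella}.
\end{remark}

\end{document}
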